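\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathrm M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
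\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The Sato--Tate conjecture for products of building blocks]{Summation formulas and the Sato--Tate conjecture for products of building blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sato--Tate conjecture for all abelian varieties of $\GL_2$-type over totally real fields, for their products with each other and with CM abelian varieties, and for all twists of these over arbitrary finite extensions. This removes from a theorem of Fit\'e and Guitart both the bound on the center of the endomorphism algebra and the solvability of the endomorphism field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An abelian variety $C$ over a number field is of \emph{$\GL_2$-type} if $\End(C)$ contains a number field of degree $\dim C$. It is \emph{potentially of $\GL_2$-type} if $\End(C_{\Qbar})$ does. Let $k$ be a totally real field. By a \emph{$k$-block} we mean a simple abelian variety over $\Qbar$, without CM, which is an isogeny factor of $C_{\Qbar}$ for some $C$ of $\GL_2$-type over $k$. Our main result is the following.

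\begin{theorem}\label{thm:1}
Let $k$ be a totally real field, let $K/k$ be any finite extension, and let $A$ be an abelian variety over $K$. If every simple factor of $A_{\Qbar}$ has CM or is a $k$-block, then the Sato--Tate conjecture holds for $A$.
\end{theorem}

Now let $A_0$ be potentially of $\GL_2$-type over a totally real field $k_0$, and without potential CM. Let $M$ be the center of $\End(A_{0,\Qbar})$. Let $k/k_0$ be the field of definition of the elements of $M$, and $K_0/k_0$ that of all the endomorphisms. Fit\'e and Guitart \cite[Thm.~1.2]{FG} proved the Sato--Tate conjecture for $A_0$ under three conditions: $[M:\Q]\leq 2$, the extension $K_0/k_0$ is solvable, and $k=k_0$. We remove the first two and weaken the third.

\begin{theorem}\label{thm:2}
Suppose that $k=k_0$ or, more generally, that $k$ is a totally real compositum of quadratic extensions of $k_0$. Then the Sato--Tate conjecture holds for $A_0$ over every finite extension of $k_0$.
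\end{theorem}

We have not been able to remove the third condition altogether. An element of order greater than $2$ in $\Gal(k/k_0)$ leads to higher Asai $L$-functions, which our method does not reach. Our use of modularity also requires $k$ to be totally real.

The identity component of the Sato--Tate group of $A_0$ is $\mathrm{SU}(2)^{[M:\Q]}$. The case of one factor goes back to \cite{HSBT10,BLGG11}, and Harris \cite{Har09} treated two factors by means of Rankin--Selberg $L$-functions. The results of Johansson \cite{Joh17} and N.~Taylor \cite{Tay20} on abelian surfaces build on this, as do those of \cite{FG}. Versions with a Chebotarev condition, for restricted classes of Galois extensions, are in \cite{MM09,Won19,Amr22}. The unconditional results in the literature known to us involve at most two factors $\mathrm{SU}(2)$, since the automorphy of symmetric powers gives no access to a third. Theorem \ref{thm:1} allows any number of factors and any Chebotarev condition.

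\begin{corollary}\label{cor}
Over every number field, the Sato--Tate conjecture holds for:
\begin{enumerate}[i)]
\item the abelian variety $A_f$ attached to any newform $f\in S_2(\Gamma_1(N))$;
\item the Jacobians $J_0(N)$ and $J_1(N)$;
\item any product of elliptic curves with totally real $j$-invariants.
\end{enumerate}
\end{corollary}

The proof uses two auxiliary statements on Hilbert modular forms of weight two. If such a form has a base change to all totally real extensions, then it has one to all finite extensions (Section \ref{sec:bc}). Its tensor product with any cuspidal representation is then weakly automorphic (Section \ref{sec:tensor}). Lacking a reference, we prove both in the form that we need, starting from the summation formulas of Section \ref{sec:sum}. The closest published results are solvable base change \cite{Lan80}, base change to totally real fields \cite{Die15} (see also \cite{DG26}), and the tensor products of \cite{Ram00,KS02}. Section \ref{sec:ST} deduces the theorems.

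Several of the tools are borrowed. The orbital integrals are those of Jacquet and Rallis \cite{JR11}, except that our characters are not automorphic. The induction on partial Fourier transforms follows W.~Zhang \cite{Zha14}. Deriving a functional equation from the Kuznetsov formula is an idea from ``beyond endoscopy''; see \cite{Her12}. Our test functions are variants of Howe vectors and of the microlocalized vectors of \cite{NV21}. Section \ref{sec:ST} uses R.~Taylor's potential modularity method \cite{Tay02} and the Brauer argument of \cite{HSBT10}.

\subsection*{Conventions and notations.}
Abelian varieties are taken up to isogeny. Fix a prime $\ell$ and an isomorphism $\Qbar_\ell\simeq\C$. The Sato--Tate group is a maximal compact subgroup of the kernel of the similitude character on the complexified $\ell$-adic monodromy group. The conjecture asserts that the normalized Frobenius classes, ordered by norm, are equidistributed in it; see \cite[\S4]{FG}.

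For a number field $F$, we write $\A$ for its adeles and $\psi$ for a nontrivial character of $\A/F$. At a finite place, $\cO$ is the ring of integers and $\varpi$ a uniformizer. A matrix is \emph{separable} if its characteristic polynomial is. We put $g^{-t}=(g^t)^{-1}$.

The height of $z\in\A^N$ is $\|z\|=\prod_v\max(1,|z_1|_v,\dots,|z_N|_v)$. Given a parameter $R\geq2$, a quantity is \emph{tame} if its height is $R^{O(1)}$. Polynomials in tame quantities are tame. An idele satisfies $\|z^{-1}\|=\|z\|/|z|$, so a tame idele with $|z|\geq R^{-O(1)}$ has tame inverse. The number of tame rational points is $R^{O(1)}$, and so is the volume of the set of $g$ with $g^{\pm1}$ tame in a general linear or unipotent adelic group.

\section{Summation formulas for orbital integrals}\label{sec:sum}

Let $F$ be a number field and let $\tau=\otimes\tau_v$ be an irreducible admissible representation of $\GL_2(\A)$ satisfying the following.

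\begin{hypothesis}\label{hyp}
The central character $\omega$ of $\tau$ is trivial on $F^\times$. Each $\tau_v$ is the generic constituent of the representation induced from two characters $\chi_{1,v},\chi_{2,v}$. Either both are unitary, or they are $\beta_v|\cdot|^{1/2},\beta_v|\cdot|^{-1/2}$ with $\beta_v$ unitary. In the latter case we call $v$ \emph{special}.
\end{hypothesis}

The characters $\chi_i=\otimes\chi_{i,v}$ of $\A^\times$ need not be trivial on $F^\times$, but their product $\omega$ is. For an \'etale $F$-algebra $E$, the characters $\chi_i\circ\Nm$ define the local base changes of $\tau$, and hence a representation $\tau_E$. We call $E$ \emph{good} if $\tau_E$ is cuspidal automorphic over every field factor of $E$.

\textbf{Voronoi summation.} For a Schwartz function $\Psi$ on $E_v\times E_v$, put
\begin{gather*}
W_\Psi(\alpha)=|\alpha|^{1/2}\int_{E_v^\times}\Psi(b,\alpha/b)\,\chi_1(\Nm b)\chi_2(\Nm(\alpha/b))\,d^\times b,\\
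\cF\Psi(b,c)=\iint\Psi(b',c')\,\psi(\Tr(cb'+c'b))\,db'dc'.
\end{gather*}
By \cite[\S\S1,3,5,6]{JL70}, the $W_\Psi$ are the restrictions to $\diag(\alpha,1)$ of the Whittaker functions of the induced representation, and the Weyl element acts through $\cF$. If $v$ is not special, they form the Kirillov model of $\tau_{E,v}$. If $v$ is special, this model consists of the $W_\Psi$ such that
\begin{equation}\label{eq:cusp}
\int_{E_v^\times}\Psi(b,\alpha/b)\,|b|\,d^\times b=0\qquad\text{for all }\alpha\in E_v\smallsetminus E_v^\times.
\end{equation}
Indeed, for each field factor, evaluation at $\alpha=0$ is the projection to the one-dimensional quotient. In particular $\cF$ preserves \eqref{eq:cusp}.

Suppose that $E$ is good and that $\Psi=\otimes\Psi_v$ satisfies \eqref{eq:cusp} at the special places. A cusp form takes the same value at the identity and at the Weyl element, so
\begin{equation}\label{eq:vor}
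\sum_{\alpha\in E^\times}W_\Psi(\alpha)=\sum_{\alpha\in E^\times}W_{\cF\Psi}(\alpha).
\end{equation}
This applies in particular if $\cF\Psi_v$ is supported on $E_v^\times\times E_v^\times$ at each special place. Under that condition it also holds with $\chi_i^{-1}$ in place of $\chi_i$, as one sees by twisting by $\omega^{-1}$ and exchanging the variables.

\textbf{Orbital integrals.} Let $\mathfrak X_n$ be the space of triples $z=(X,b,c)$, with $X\in\M_n$, $b$ a column and $c$ a row. The group $G=\GL_n$ acts by $zg=(g^{-1}Xg,g^{-1}b,cg)$. Let $\Delta(X,b)$ be the determinant of the Krylov matrix $(b,Xb,\dots,X^{n-1}b)$. We call $z$ \emph{regular} if $b$ and $c$ are both cyclic for $X$, and we then put
$$
\kappa(z)=\chi_1(\Delta(X,b))\,\chi_2(\Delta(X^t,c^t)).
$$
Thus $\kappa(zg)=\kappa(z)\mu(g)$, where $\mu=(\chi_2/\chi_1)\circ\det$. For a Schwartz function $\Phi$ on $\mathfrak X_n(\A)$, define
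$$
I(\Phi)=\sum_{z}\int_{G(\A)}(\Phi\kappa)(zg)\,dg,
$$
where $z$ runs over the regular rational orbits.

This converges absolutely. Choose $z$ with Krylov matrix $1$, and suppose that $zg$ is tame. Its Krylov matrix $g^{-1}$ is then tame. Its two determinants $\Delta$ are tame and their product lies in $F^\times$, so $g$ and $z$ are tame as well. Hence the region $\|zg\|\leq R$ has mass $R^{O(1)}$ for $|\kappa|\,dg$, while $\Phi$ decreases rapidly.

Write $I=\sum_PI_P$ according to the characteristic polynomial $P$ of $X$. Let $\cF$ be the Fourier transform in $(b,c)$ with kernel $\psi(cb'+c'b)$. Let $\cG$ be the Fourier transform in $X$ with kernel $\psi(\Tr XY)$. They commute with each other and with $G$.

\textbf{Descent.} Let $o$ be a point with closed orbit in one of the two factors $\{X\}$, $\{(b,c)\}$ of $\mathfrak X_n$. Let $H$ be its stabilizer and $\mathcal V$ the other factor. In the two cases below, the map $(g,w)\mapsto(og,wg)$ makes $G\times\mathcal V$ a principal $H$-bundle over $oG\times\mathcal V$ on $F_v$-points. So the restriction of a local Schwartz function $\Phi$ is the fiber integral of a Schwartz function $\tilde\Phi$ (for archimedean $v$, see \cite[Thm.~B.2.4]{AG09}). We call $\Phi^\flat(w)=\int_G\tilde\Phi(g,w)\mu(g)dg$ a \emph{descent} of $\Phi$. It satisfies
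\begin{equation}\label{eq:desc}
\int_G\Phi(og,wg)\mu(g)\,dg=\int_H\Phi^\flat(wh)\mu(h)\,dh.
\end{equation}
The Fourier transform of $\Phi^\flat$ is a descent of the Fourier transform of $\Phi$ along $\mathcal V$. For global data, we take $\Phi_v^\flat$ to be the characteristic function of $\mathcal V(\cO)$ at almost all places.

(a) Let $o=\gamma$ be separable with characteristic polynomial $P$, and put $E=F[\gamma]$. Then $H=E^\times$, and the trace form identifies $\mathcal V$ with $E\times E$. Since $\Delta(\gamma,b)$ is a constant multiple of $\Nm b$, and likewise for $c$, there is a constant $C_\gamma\neq0$ with
\begin{equation}\label{eq:IP}
I_P(\Phi)=C_\gamma\sum_{\alpha\in E^\times}W_{\Phi^\flat}(\alpha).
\end{equation}

(b) Let $o=(e_n,ae_n^t)$ with $a\neq0$, so that $H=\GL_{n-1}$. Write $X=\left(\begin{smallmatrix}X'&b'\\c'&d\end{smallmatrix}\right)$. For fixed $d$, the descent is a function $\Phi_{a,d}$ of $(X',b',c')\in\mathfrak X_{n-1}$. The descent of $\cG\Phi$ is obtained from the $\Phi_{a,d}$ by applying $\cF$, $\cG$ and the Fourier transform in $d$. Note that
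\begin{equation}\label{eq:peel}
\Delta(X,e_n)=(-1)^{n-1}\Delta(X',b').
\end{equation}

\textbf{Special places.} Let $v$ be special, so that $\mu_v=|\det|^{-1}$. For a local triple $z$ with $X$ separable, $b$ cyclic and $c$ arbitrary, put $O(z,\Phi)=\int_G\Phi(zg)|\det g|^{-1}dg$. By descent (a), this is a multiple of the integral in \eqref{eq:cusp}. In particular it converges absolutely and is continuous in $c$. Call $\Phi$ \emph{cuspidal} if $O(z,\Phi)=0$ whenever $c$ is not cyclic; equivalently, all its descents (a) satisfy \eqref{eq:cusp}. A global $\Phi=\otimes\Phi_v$ is cuspidal if it is so at all special places. By \eqref{eq:vor} and \eqref{eq:IP},
\begin{equation}\label{eq:vorP}
I_P(\Phi)=I_P(\cF\Phi)\quad\text{if $\Phi$ is cuspidal, $P$ is separable and $F[T]/(P)$ is good.}
\end{equation}

\begin{lemma}\label{lem:cusp}
If a local function $\Phi$ is cuspidal, then so are $\cF\Phi$, $\cG\Phi$ and all the $\Phi_{a,d}$.
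\end{lemma}

\begin{proof}
The case of $\cF$ is clear. For the others we use induction on $n$, the case $n=0$ being vacuous. If $b$ is cyclic, then $c\mapsto Q=c\operatorname{adj}(T-X)b$ identifies rows with polynomials of degree less than $n$. The coefficient of $T^{n-1}$ is $cb$, and $c$ is cyclic if and only if $Q$ is prime to $P$. In case (b) we have $Q=aP'$, where $P'$ is the characteristic polynomial of $X'$. When $P$ and $P'$ are both separable, \eqref{eq:desc} gives
\begin{equation}\label{eq:OO}
O((X,e_n,ae_n^t),\Phi)=O((X',b',c'),\Phi_{a,d}).
\end{equation}
Fix $X'$ separable and $b'$ cyclic. Then $(c',d)\mapsto P$ is a bijection onto the monic polynomials of degree $n$, and $c'$ fails to be cyclic exactly when $P$ and $P'$ have a common factor. We can perturb $P$ to a separable polynomial while keeping an irreducible common factor. By continuity, $\Phi_{a,d}$ is cuspidal.

By induction, the descents (b) of $\cG\Phi$ are therefore cuspidal. So \eqref{eq:OO} gives $O(z,\cG\Phi)=0$ when $Q$ is separable of degree $n-1$ and not prime to $P$. Perturbing $Q$ as above extends this to all $Q\neq0$ not prime to $P$.

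For $c=0$, the integral $O(z,\Phi)$ is a nonzero multiple of the ordinary orbital integral at $X$ of $X\mapsto\int\Phi(X,b,0)db$. By Harish-Chandra, the Fourier transform of a regular semisimple orbital integral is a locally integrable invariant function. Hence the vanishing of all these orbital integrals is preserved by $\cG$.
\end{proof}

Let $J_n\in\M_n(\Z)$ have entries $1$ next to the diagonal and $0$ elsewhere. It is separable. Call a finite odd place $u$ \emph{auxiliary} if $\tau_u$ is unramified, $\psi_u$ has conductor $\varpi^2\cO$, and $J_1,\dots,J_n$ are separable modulo $\varpi$. Let $f_n(X)$ be $\psi_u(-\Tr X^2/2)$ on $J_n+\varpi\M_n(\cO)$, and $0$ elsewhere. On this ball $f_n$ is proportional to $\psi_u(-\Tr J_nX)$, so its Fourier transform is supported on the same ball. Let $\Omega_n$ be the set of $(b,c)\equiv(e_n,e_n^t)\pmod\varpi$.

\begin{proposition}\label{prop:poisson}
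Suppose that all extensions of $F$ of degree less than $n$ are good. Let $\Phi=\otimes\Phi_v$ be cuspidal. Suppose that $\Phi_u=f_n\otimes\varphi$ at some auxiliary place $u$, with $\varphi$ supported in $\Omega_n$. Then $I(\Phi)=I(\cG\Phi)$.
\end{proposition}

\begin{proof}
We use induction on $n$. Only triples with $a=cb\neq0$ contribute to either side. By \eqref{eq:desc} and \eqref{eq:peel}, the contribution of a given $a$ to $I(\Phi)$ is $\sum_{d\in F}I(\Phi_{a,d})$, times a constant depending only on $a$. The same holds for $\cG\Phi$, with the same constant. For $n=1$ the claim is now Poisson summation in $d$.

Let $n\geq2$. The set $\Omega_n\cap\{cb=a\}$ is empty or a single orbit of $1+\varpi\M_n(\cO)$, and this group fixes $f_n$. So the descent at $u$ can be taken to be a multiple of $f_n$. For fixed $d$, this is a multiple of
$$
f_{n-1}(X')\cdot\psi_u(-c'b')1_{\Omega_{n-1}}(b',c').
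$$
The first factor forces $X'$ to be separable, and the Fourier transform of the second is supported in $\Omega_{n-1}$. Hence \eqref{eq:vorP}, Lemma \ref{lem:cusp} and induction give
$$
I(\Phi_{a,d})=I(\cF\Phi_{a,d})=I(\cG\cF\Phi_{a,d}).
$$
Poisson summation in $d$ completes the proof.
\end{proof}

\section{Base change beyond totally real fields}\label{sec:bc}

A completed $L$-function is \emph{nice} if it and its dual are entire, bounded in vertical strips, and related by the standard functional equation. We use the converse theorem of \cite{CPS94} in the following form.

\begin{theorem}[Cogdell--Piatetski-Shapiro]\label{thm:conv}
Let $\Pi$ be an irreducible admissible representation of $\GL_N(\A)$ with automorphic central character, whose Euler product converges in a half-plane. Let $S$ be a finite set of finite places and $\eta$ a Hecke character. Suppose that $L(s,\Pi\times\sigma\eta)$ is nice for all cuspidal $\sigma$ on $\GL_j$, $j<N$, which are unramified at $S$. Then $\Pi$ agrees outside $S$ with an automorphic representation.
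\end{theorem}

Let $\cB$ be the field of meromorphic functions on $\C$ which, on every vertical strip, are quotients of bounded holomorphic functions. It contains local $L$-factors, local zeta integrals and completed Rankin--Selberg $L$-functions. \emph{An entire $f\in\cB$ which is bounded on two vertical lines is bounded between them.} Indeed, on a larger strip of width $w$, the function $\log^+|f|$ has a positive harmonic majorant. Between the two lines this majorant is $O(e^{\pi|\Im s|/w})$ by Harnack's inequality, so Phragm\'en--Lindel\"of applies.

\begin{theorem}\label{thm:bc}
Let $F$ be totally real and let $\tau$ satisfy Hypothesis \ref{hyp}. Suppose that $\tau$ comes from a Hilbert newform of parallel weight two whose $\ell$-adic representation is strongly irreducible. If every totally real extension of $F$ is good, then every finite extension of $F$ is good.
\end{theorem}

Here the real places are special. Put $Z(s,\Psi,\nu)=\int W_\Psi(\alpha)\nu(\alpha)|\alpha|^{s-1/2}d^\times\alpha$. This is a Tate integral of $\Psi$ in both variables.

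\begin{lemma}\label{lem:real}
Let $\gamma\in\M_n(\R)$ be separable, with $n\geq3$, and put $E=\R[\gamma]$. Let $\nu$ be a unitary character of $E^\times$, and let $0<\Re s_0<1$. There is a cuspidal $\Phi$ on $\mathfrak X_n(\R)$ such that:
\begin{enumerate}[i)]
\item its descent at $\gamma$ satisfies $Z(s_0,\Phi^\flat,\nu)\neq0$;
\item every matrix $Y$ occurring in the support of $\cG\Phi$ has a real eigenvalue, and has only real eigenvalues if $E$ has a factor $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $E=E_0\times E'$, where $E_0$ is a field, real if possible. Identify rows and columns with $E$. We first find units $b_0,c_0$ of $E_0$, units $p,q$ of $E'$, and a matrix $Y$ with
\begin{equation}\label{eq:comm}
[Y,\gamma]=b_0p-qc_0\qquad(\text{$b_0,q$ columns; $c_0,p$ rows}),
\end{equation}
such that $(Y,b_0,c_0)$ is regular and all matrices near $Y$ are as in ii). The right side of \eqref{eq:comm} is orthogonal to $E$, so the solutions $Y$ form a coset of $E$.

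If $E_0=\R$, take $b_0=c_0=1$ and $Y=\left(\begin{smallmatrix}y_0&p'\\1&y'\end{smallmatrix}\right)$, with $y'$ a generator of $E'$. Choose $y_0$ and $p'$ so that $Y$ has $n$ distinct real eigenvalues, none of them an eigenvalue of $y'$. Then $p'$ is a unit, and all the conditions hold.

Otherwise $E$ is totally complex, and $\det Y<0$ suffices for ii). Diagonalize $\gamma$, with eigenvalues $\lambda_j$ for $j\in\{0,\bar0\}$ on $E_0$ and $\lambda_i$ on $E'$. The diagonal of $Y$ is free. Its only other nonzero entries are
$$
Y_{ji}=\frac{b_jp_i}{\lambda_i-\lambda_j},\qquad Y_{ij}=\frac{q_ic_j}{\lambda_i-\lambda_j}.
$$
The unit and regularity conditions are Zariski open, and we may check over $\C$ that they are nonempty. For $p=0$, $c_{\bar0}=0$ and generic values of the other parameters, $Y$ is triangular and the column $(b_0,b_{\bar0},0,\dots,0)^t$ is cyclic. The row is treated symmetrically. It remains to find one real point with $\det Y<0$. Let $p,q$ be supported on one pair $\{1,\bar1\}$, and let the diagonal entries outside this pair be $1$. Choose $Y_{11}$ so that the Schur complement on $\{1,\bar1\}$ has zero diagonal. Then
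$$
\det Y=-\left|2q_1\bar p_1\Re\frac{b_0c_0}{(\lambda_1-\lambda_0)(\bar\lambda_1-\lambda_0)}\right|^2,
$$
which is negative for a suitable choice.

Take nonnegative bump functions $\hat f$, $\varphi_0$ and $\varphi'$ with small supports around $Y$, $(b_0,c_0)$ and $0\in E'\times E'$ respectively. Let $f$ be the inverse Fourier transform of $\hat f$. Writing now $b=(b_0,b')$ and $c=(c_0,c')$ for variable vectors, put
$$
\Phi_\epsilon(X,b,c)=f((X-\gamma)/\epsilon)\,\varphi_0(b_0,c_0)\,\varphi'(b'/\epsilon,c'/\epsilon).
$$
For small $\epsilon>0$, the function $\cG\Phi_\epsilon$ satisfies ii) and is supported on regular triples. It is therefore cuspidal, and so is $\Phi_\epsilon$ by Lemma \ref{lem:cusp}.

Near $\gamma$, parametrize its orbit by $g=1+\epsilon U$ with $U\in E^\perp$, so that $g^{-1}\gamma g=\gamma+\epsilon[\gamma,U]+O(\epsilon^2|U|^2)$. Use this section to form the descent. We claim that $\epsilon^{n-n^2}\Phi_\epsilon^\flat((b_0,\epsilon b'),(c_0,\epsilon c'))$ converges in the Schwartz topology to a positive multiple of
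$$
\Psi(b,c)=\varphi_0(b_0,c_0)\int_{E^\perp}f([\gamma,U])\,\varphi'\big(b'-(Ub_0)',\,c'+(c_0U)'\big)\,dU.
$$
Indeed, the part of the orbit outside a fixed small neighborhood of $\gamma$ contributes $O(\epsilon^N)$ to every seminorm, for every $N$. Inside that neighborhood, the rescaled integrand and its derivatives in $(b,c)$ are $O((1+|U|)^{-N})$ and are supported on $|b|+|c|\ll1+|U|$. So dominated convergence applies.

Equation \eqref{eq:comm} says that $\Tr(Y[\gamma,U])=pUb_0-c_0Uq$. Hence the Fourier transform of $\Psi$ in $(b',c')$, evaluated at $(p,q)$, is proportional to $\varphi_0(b_0,c_0)\hat\varphi'(p,q)$ times the integral of $\hat f$ over the solutions of \eqref{eq:comm}. Apart from the nearly constant factor $\hat\varphi'$, this is a nonnegative bump function near a point of $E^\times\times E^\times$. Its integral against a given quasi-character is nonzero if the supports are small enough.

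By Tate's local functional equation, $Z(s,\Psi,\nu)$ is such an integral divided, up to sign, by $\gamma(s,\tau_{E'}\otimes\nu,\psi)$. This factor is finite and nonzero at $s_0$, because $\tau_{E'}$ is tempered. Thus $Z(s,\Psi,\nu)$ has order $0$ at $s_0$. Tate integrals divided by their $L$-factors are entire, and depend continuously on the Schwartz function, locally uniformly in $s$. So i) holds for $\Phi_\epsilon$ when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bc}]
We use induction on $n=[E:F]$, the case $n\leq2$ being in \cite{Lan80}. For $n\geq3$ we run the following argument twice: first for the fields $E$ with a real place above every real place of $F$, and then for all $E$.

Call a unitary Hecke character $\nu$ of $E$ exceptional if $|L(s,\tau_E\otimes\nu)|\gg(s-1)^{-1}$ as $s\to1^+$. The Hecke eigenvalues of $\tau_E$ satisfy $|a_\p|\leq2$. If $\nu_1,\dots,\nu_N$ are distinct exceptional characters, then Cauchy--Schwarz applied to $\sum_\p a_\p\sum_j\nu_j(\p)\Nm\p^{-s}$ gives $N\leq2\sqrt N$. So there are at most four of them.

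Choose two large places $u,u'$ which split completely in $E$ and in the splitting field of $J_n$, and above which the exceptional characters are unramified. Choose $\psi$ so that both places are auxiliary. Choose a generator $\gamma$ of $E$ whose characteristic polynomial $P$ is congruent to that of $J_n$ modulo $u$ and $u'$. Define a cuspidal $\Phi=\otimes\Phi_v$ as follows.
\begin{itemize}
\item At the real places, use Lemma \ref{lem:real}.
\item Let $\Phi_u=f_n\otimes1_{\Omega_n}$, and define $\cF\Phi_{u'}$ by the same formula.
\item At the other places, let $W_{\Phi_v^\flat}$ be any prescribed element $W_{\Psi_v}$ of the Kirillov model of $\tau_{E,v}$, with the standard choice almost everywhere.
\end{itemize}
To achieve the last point, push forward $\Psi_v(b,c)$ under $(g,\gamma',b,c)\mapsto(\gamma',b,c)g$, where $g$ and $\gamma'$ range over small compact open neighborhoods of $1\in G(F_v)$ and $\gamma\in E_v$. All descents (a) of the resulting function are multiples of $\Psi_v$, so it is cuspidal if $v$ is special.

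Every characteristic polynomial occurring in $I(\cG\Phi)$ or $I(\cF\cG\Phi)$ is separable, because of the place $u$. It defines a good algebra, by Lemma \ref{lem:real} ii) and the cases already known. Using Proposition \ref{prop:poisson} at $u$, then \eqref{eq:vorP}, and then Proposition \ref{prop:poisson} at $u'$, we obtain
$$
I(\Phi)=I(\cG\Phi)=I(\cG\cF\Phi)=I(\cF\Phi).
$$
At one further finite place, restrict $\Phi$ to characteristic polynomials in a shrinking neighborhood of $P$. By absolute convergence, $I_P(\Phi)=I_P(\cF\Phi)$.

Thus \eqref{eq:vor} holds for $W=W_{\Phi^\flat}$. It also holds for the translates of $W$ by ideles which are trivial above $\infty$, $u$ and $u'$. These ideles are dense in $\A_E^\times/E^\times$, so it holds for all translates. Hecke's argument now shows, for every unitary Hecke character $\nu$, that $Z(s,\Phi^\flat,\nu)$ is entire, bounded in vertical strips, and equal to $Z(1-s,\cF\Phi^\flat,\nu^{-1}\omega_E^{-1})$.

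Suppose that $\nu$ has conductor exponent $1$ at every place above $u$ and $u'$. On the part of the support of $\Phi_u$ with characteristic polynomial $P$, the function $\Phi_u\kappa$ is constant, and the invariant $\alpha$ is a unit which is constant modulo $\varpi$. So the local zeta integral at $u$ is a nonzero constant. By the local functional equation, the one at $u'$ is a nonzero monomial. The $L$-factors at these places are $1$.

Given $s_0$ with $0<\Re s_0<1$, we can therefore choose $\Phi$ so that $Z(s,\Phi^\flat,\nu)$ is $L(s,\tau_E\otimes\nu)$ times an entire function in $\cB$ which is nonzero at $s_0$. It follows that the completed function $L(s,\tau_E\otimes\nu)$ lies in $\cB$, satisfies the functional equation, and is holomorphic off the lines $\Re s=0,1$. A pole on either line would produce an exceptional character ramified above $u$. Hence this $L$-function is nice.

By Theorem \ref{thm:conv}, $\tau_E$ agrees away from $u,u'$ with an automorphic representation. If that representation were not cuspidal, it would come from two Hecke characters. By the infinitesimal character, these would be algebraic after a half-integral twist. The $\ell$-adic representation of $\tau$ would then be reducible over $E$, which is excluded. Repeating the argument with two other places and using strong multiplicity one, we conclude that $E$ is good.
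\end{proof}

\section{Tensor products}\label{sec:tensor}

\begin{theorem}\label{thm:tensor}
Let $F$ be totally complex and let $\tau$ satisfy Hypothesis \ref{hyp} with no archimedean special place. Suppose that every finite extension of $F$ is good. Let $\pi_0$ be a unitary cuspidal representation of $\GL_{n_0}(\A)$. Then $\tau\boxtimes\pi_0$ agrees almost everywhere with an isobaric automorphic representation.
\end{theorem}

Put $n=2n_0$ and $m=n-1$. We prove the functional equation of $L(s,\tau\times\pi\times\pi')$ for $\pi$ on $\GL_n$ and $\pi'$ on $\GL_m$. The average of these $L$-functions is a sum $\Sigma_0$ given by two Kuznetsov formulas. Applying \eqref{eq:vor} in degrees $1,\dots,m$ turns it into a sum $\Sigma_m$ which is invariant under duality.

\textbf{The sums $\Sigma_k$.} Embed $G_k=\GL_k$ in the upper left corner of $G_n$, and let $z_{[k]}$ denote the upper left $k\times k$ block of a matrix $z$. Let $N_k\subset G_k$ be the upper unitriangular group, with its character $\psi(u)=\psi(\sum u_{i,i+1})$. Let $U_k\subset N_n$ be the unipotent radical of type $(k,1,\dots,1)$, with $U_0=N_n$. Put $Q_k=G_m\cap G_kU_k$.

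For $A=\left(\begin{smallmatrix}A_1&b\\c&d\end{smallmatrix}\right)\in G_{k+1}$ and $B\in G_k$, put
$$
\Delta_1(A,B)=\Delta(A_1B^{-1},b),\qquad\Delta_2(A,B)=\Delta_1(A^t,B^t).
$$
For $k=0$ both are $1$. Call $(A,B)$ regular if $\Delta_1\Delta_2\neq0$. The action $(A,B)\mapsto(hAh'^t,hBh'^t)$ of $G_k^2$ multiplies $\Delta_1$ by $\det h$ and $\Delta_2$ by $\det h'$.

Let $\varphi_1\in C_c^\infty(G_n(\A))$ and $\varphi_2\in C_c^\infty(G_m(\A))$ be factorizable. Write $\chi(x,y)=\chi_1(\det x)\chi_2(\det y)$. For $0\leq k\leq m$, define
\begin{gather*}
\varphi_1^{(j)}(x,y;\gamma)=\iint_{U_j(\A)^2}\varphi_1(x^{-1}u\gamma u'^ty^{-t})\psi(u)\psi(u')\,du\,du',\\
\Sigma_k=\sum_{\gamma_1,\gamma_2}\frac1{\chi_1(\Delta_1)\chi_2(\Delta_2)}\iint_{G_m(\A)^2}\varphi_1^{(k+1)}(x,y;\gamma_1)\,\varphi_2(x^{-1}\gamma_2y^{-t})\,\chi(x,y)\,dx\,dy.
\end{gather*}
Here $\gamma_1=\diag(A,t_{k+2},\dots,t_n)$ and $\gamma_2=\diag(B,t'_{k+1},\dots,t'_m)$. The $t_i,t_i'$ run over $F^\times$, and $(A,B)$ runs over the regular $G_k(F)^2$-orbits. Each term is independent of the representative.

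\begin{lemma}
The sum and the integral over $x,y$ in $\Sigma_k$ converge absolutely.
\end{lemma}

\begin{proof}
Choose $(A,B)$ so that the Krylov matrices defining $\Delta_1$ and $\Delta_2$ are $1$. Up to a maximal compact subgroup on the right, write $x=aw$, with $a=\diag(h,a_{k+1},\dots,a_m)$ and $w\in U_k\cap G_m$. Write $y=a'w'$ likewise. Put $a_n=a_n'=1$ and
$$
R=2\prod_{k<i\leq m}\|a_i/a_{i+1}\|\,\|a'_i/a'_{i+1}\|.
$$
The $a_i,a_i'$ are tame. Consider the simple root subgroups in $U_{k+1}$. By smoothness at the finite places, $\varphi_1^{(k+1)}$ vanishes unless the finite parts of the above ratios are bounded. Integration by parts at infinity then bounds it by $O(R^{-N})$ times the integral over $u,u'$ of a fixed compactly supported function of $x^{-1}u\gamma_1u'^ty^{-t}$. So it suffices to show that all the variables are tame on the support.

The matrix $w^{-1}(a^{-1}\gamma_2a'^{-t})w'^{-t}$ lies in a compact subset of $G_m(\A)$. Its lower right minors $\prod_{i\geq j}t_i'/(a_ia_i')$, for $j>k$, are therefore bounded. By the product formula their absolute values are at least $R^{-O(1)}$, so their inverses are tame. Their boundedness also gives $|a_i|,|a_i'|\geq R^{-O(1)}$, so the $a_i^{-1},a_i'^{-1}$ are tame. By Gaussian elimination, $w$, $w'$ and $(a^{-1}\gamma_2a'^{-t})^{\pm1}$ are tame. The same argument applied to $\varphi_1$ shows that $a^{-1}ua$, $a'^{-1}u'a'$ and $(a^{-1}\gamma_1a'^{-t})^{\pm1}$ are tame.

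The Krylov matrices of $(h^{-1}Ah'^{-t},h^{-1}Bh'^{-t})$ are $h^{-1}$ and $h'^{-1}$, which are thus tame. Since $|\det hh'|\leq R^{O(1)}$, so are $h$ and $h'$. The tameness of all the variables follows.
\end{proof}

Put $\varphi_i^*(g)=\varphi_i(g^{-t})$, and let $\Sigma_k^*$ be the sum formed with $\varphi_i^*$, $\chi_i^{-1}$ and $\psi^{-1}$.

\begin{lemma}\label{lem:sym}
We have $\Sigma_m=\Sigma_m^*$.
\end{lemma}

\begin{proof}
Take representatives with $B=1$, and apply $g\mapsto g^{-t}$ to $A$, $x$ and $y$. By \eqref{eq:peel}, we have $\Delta_1(A,1)=(-1)^m\Delta(A,e_n)$. Hence $\Delta_1(A^{-t},1)=\delta\Delta_2(A,1)$ and $\Delta_2(A^{-t},1)=\delta\Delta_1(A,1)$, with the same $\delta=\pm(\det A)^{-m}$. The ratio of the two weights is $\omega(\delta\Delta_1\Delta_2)=1$.
\end{proof}

\textbf{Test functions.} Let $\xi$ be the companion matrix of $(T-1)^n$, with $\xi e_i=e_{i+1}$ for $i<n$. Then $\xi'=\xi_{[m]}$ is the companion matrix of $T^m$. Let $\mathcal H$ be the space of pairs $(H,H')\in\M_n\times\M_m$ such that $H\xi=\xi^tH$ and $H'\xi'=\xi'^tH'$. With indices starting at $0$, these are the Hankel matrices $(h_{i+j})$ and $(h'_{i+j})$, where $h_j$ is a polynomial in $j$ of degree at most $m$ and $h_j'=0$ for $j\geq m$.

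Call any pair $(H,H')\in G_n\times G_m$ \emph{generic} if all the blocks $H_{[k]},H'_{[k]}$ are invertible and $\prod_{k=1}^m\det(H'_{[k]}-\lambda H_{[k]})$ is a separable polynomial in $\lambda$.

\begin{lemma}
The generic pairs form a nonempty Zariski open subset of $\mathcal H$.
\end{lemma}

\begin{proof}
The block $H_{[k]}$ is invertible if $h_j$ has degree $k-1$, and $H'_{[k]}$ is invertible if $h'_j=\delta_{j,k-1}$. For $\lambda\neq0$, the $h_j'-\lambda h_j$ with $0\leq j\leq2m$ are linear coordinates on $\mathcal H$. In these coordinates our determinants are the universal Hankel determinants $D_k$. These are irreducible by induction. Indeed, $D_k$ is linear in its last variable with coefficient $D_{k-1}$, and the antidiagonal matrix shows that $D_{k-1}\nmid D_k$ for $k\geq2$. Their product is thus squarefree in $\Q[\mathcal H][\lambda^{\pm1}]$, and so has nonzero discriminant in $\lambda$.
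\end{proof}

Let $v$ be a finite place, and let $(H,H')\in\mathcal H$ be a generic pair in $G_n(\cO)\times G_m(\cO)$. Let $r\geq1$ be so large that all pairs congruent to it modulo $\varpi^r$ are generic. Suppose that $\psi_v$ has conductor $\varpi^{2r}\cO$. Then $\theta(1+Z)=\psi_v(\Tr\xi Z)$ is a character of $\Gamma=1+\varpi^r\M_n(\cO)$, equal to $\psi$ on $\Gamma\cap N_n$. Put $\Gamma'=\Gamma\cap G_m$. The associated \emph{packet} is the pair of functions
$$
\varphi_{1,v}(gH^{-1})=\theta(g)^{-1}\quad(g\in\Gamma),\qquad\varphi_{2,v}(gH'^{-1})=\theta(g)\quad(g\in\Gamma'),
$$
extended by zero. The equations defining $\mathcal H$ give $\varphi_{1,v}(gzg'^t)=\theta(gg')^{-1}\varphi_{1,v}(z)$ for $g,g'\in\Gamma$. Similarly, $\varphi_{2,v}$ transforms by $\theta(gg')$ under $\Gamma'$.

\begin{lemma}\label{lem:supp}
Let $1\leq j\leq n$. Suppose that a function $f$ on $G_n(F_v)$ satisfies $f(uxg)=\psi(u)\theta(g)f(x)$ for $u\in U_j$ and $g\in\Gamma$. Then $f|_{G_m}$ is supported on $Q_{j-1}\Gamma'$. If instead $j\leq m$ and the entry $u_{j,j+1}$ is omitted from the character $\psi(u)$, then $f|_{G_m}=0$.
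\end{lemma}

\begin{proof}
The case $j=n$ is trivial. By descending induction, it suffices to consider $h\in G_j$ with $f(h)\neq0$. Translate $h$ on the right by the unipotent matrix with $z\in(\varpi^r\cO)^j$ in column $j+1$. This gives $\psi_v((hz)_j)=\psi_v(z_j)$. So the last row of $h$ is congruent to $e_j^t$ modulo $\varpi^r$, and $h\in Q_{j-1}\Gamma'$. In the second case we get $1=\psi_v(z_j)$ for all such $z$, which is false.
\end{proof}

\begin{proposition}\label{prop:ladder}
Suppose that $(\varphi_{1,v},\varphi_{2,v})$ is a packet at every special place, and at one place at least. Then $\Sigma_k=\Sigma_{k-1}$ for $1\leq k\leq m$.
\end{proposition}

\begin{proof}
Let $v$ be a place with a packet. The block $(z^{-1})_{[k]}$ is unchanged by $z\mapsto uzu'^t$ for $u,u'\in U_k$. Consider a nonzero term of $\Sigma_k$ or $\Sigma_{k-1}$. By Lemma \ref{lem:supp}, the pair $((\gamma_1^{-1})_{[k]},(\gamma_2^{-1})_{[k]})$ is $G_k(F_v)^2$-equivalent to the $k\times k$ blocks of a generic pair. For $\Sigma_k$ this shows that the last diagonal entry $d$ of $A$ is nonzero, so that
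$$
A=\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}A_0&0\\0&d\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix},
$$
and that $A_0B^{-1}$ is separable.

Fix $A_0$, $B$, $d$, the $t_i,t_i'$, and $x,y$. Then
$$
\Psi(b,c)=\varphi_1^{(k+1)}(x,y;\gamma_1)\,\varphi_2(x^{-1}\gamma_2y^{-t})
$$
is a Schwartz function of the adelic variables $(b,c)$. With $\delta=\diag(A_0,d,t_{k+2},\dots,t_n)$, we have
\begin{equation}\label{eq:FT}
\cF\Psi(e_k,e_k^t)=\varphi_1^{(k)}(x,y;\delta)\,\varphi_2(x^{-1}\gamma_2y^{-t}).
\end{equation}
The group $G_k^2$ acts on the arguments of $\cF\Psi$ by $(b,c)\mapsto(h'^{-t}b,ch^{-1})$. Put
$$
\Delta_1'=\Delta(A_0B^{-1},Bb),\qquad\Delta_2'=\Delta(A_0^tB^{-t},B^tc^t).
$$
These are multiplied by $\det h$ and $\det h'$ respectively.

We claim that $cBb$, $\Delta_1'$ and $\Delta_2'$ are nonzero on the support of $\cF\Psi_v$. The last part of Lemma \ref{lem:supp} shows that $b,c\neq0$ there, so we may move $(b,c)$ to $(e_k,e_k^t)$. By \eqref{eq:FT} and the same lemma, $x_v,y_v\in Q_{k-1}\Gamma'$. Hence the blocks of sizes $k-1$ and $k$ of $(A_0^{-1},B^{-1})$ are equivalent to those of a generic pair. In particular $(B^{-1})_{[k-1]}$ is invertible, which means that $cBb\neq0$. Moreover, no left or right null vector of $B^{-1}-\lambda A_0^{-1}$ has last coordinate zero, since $\lambda$ would be a common root of two consecutive determinants. This means that $\Delta_1'\Delta_2'\neq0$.

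Now choose representatives with $B=1$, and put $E=F[A_0]$. The stabilizer of $(A_0,1)$ is $\{(h,h^{-t}):h\in E^\times\}$. Adding $dbc$ to $A_0$ does not change $\Delta(A_0,b)$, so
$$
\Delta_1=d^k\Delta(A_0,b),\qquad\Delta_2=d^k\Delta(A_0^t,c^t).
$$
Since $\omega(d)=1$, the weight in $\Sigma_k$ is $\kappa(A_0,b,c)^{-1}$. The sum over $(b,c)$ modulo $E^\times$, combined with the integral over the adelic stabilizer, is therefore a constant multiple of the left side of \eqref{eq:vor} for $(\chi_1^{-1},\chi_2^{-1})$. By the claim, \eqref{eq:vor} applies. Thus $\Sigma_k$ is unchanged if we replace $\Psi$ by $\cF\Psi$. For arbitrary representatives, the weight in the new sum is $\chi_1(\Delta_1')^{-1}\chi_2(\Delta_2')^{-1}$.

In the new sum, move $(b,c)$ to $(e_k,e_k^t)$. As $d'=cBb\neq0$, the unipotent radical of the stabilizer of this pair moves $B$ in a unique way to the form $\diag(B',d')$. The remaining group is $G_{k-1}^2$. By \eqref{eq:peel},
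$$
\Delta_i'=(-1)^{k-1}d'\,\Delta_i(A_0,B')\qquad(i=1,2).
$$
The common factor disappears from the weight, because $\omega$ is trivial on $F^\times$. By \eqref{eq:FT}, the new sum is term by term equal to $\Sigma_{k-1}$. The absolute convergence of $\Sigma_k$ and $\Sigma_{k-1}$ justifies the rearrangements.
\end{proof}

The dual of a packet is a translate of a packet. To see this, note that the Hankel matrix of $h_j=\binom{j-m}m$ has the form $D=\diag(D',1)$, with $(D,D')\in\mathcal H$. It lies in $G_n(\Z)$, since $D\xi^m$ is antitriangular with antidiagonal entries $1$. The functions $g\mapsto\varphi_{i,v}^*(DgD)$ form the packet for $\psi^{-1}$ attached to $(DH^{-1}D,D'H'^{-1}D')$. This operation is a birational involution of $\mathcal H$. So we can, and always will, choose $(H,H')$ and $r$ so that both pairs are generic modulo $\varpi^r$ in the above sense. Translation by $D$ at $v$ multiplies all the $\Sigma_k^*$ by one nonzero constant. Under the hypothesis of Proposition \ref{prop:ladder}, we thus obtain
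\begin{equation}\label{eq:main}
\Sigma_0=\Sigma_m=\Sigma_m^*=\Sigma_0^*.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Let $S_0$ be a nonempty finite set of finite places containing those where $\tau$ or $\pi_0$ is ramified. Choose pairs $(H,H')$ at these places, and let $r$ be large in terms of them, $\tau$ and $\pi_0$. Choose a unitary Hecke character $\eta$ of conductor exponent $2r$ at each $v\in S_0$. By weak approximation, choose $\psi$ so that $\eta_v(1+z)=\psi_v(z)$ for $z\in\varpi^r\cO$ and $v\in S_0$. We use packets at $S_0$.

Let $\sigma$ be a unitary cuspidal representation of degree at most $m$, unramified at $S_0$. Let $S\supset S_0$ be a finite set of places outside which all the data are unramified. By Theorem \ref{thm:conv}, it suffices to show that $L(s,\tau\times\pi_0\times\sigma\eta)$ is nice.

\emph{Step 1: the spectral expansion.} Let $\cW_1(x,y)$ be the $\psi$-Whittaker coefficient, in both variables, of $\sum_{\gamma\in G_n(F)}\varphi_1(x^{-1}\gamma y^{-t})$. Define $\cW_2$ likewise from $G_m$, $\varphi_2$ and $\psi^{-1}$. If $x,y\in G_m(\A)$ and $\cW_1(x,y)\neq0$, then $x_v,y_v\in N_m\Gamma'$ for $v\in S_0$, by Lemma \ref{lem:supp}. By genericity, only the open Bruhat cells then contribute to the two kernels. Unfolding gives
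\begin{equation}\label{eq:kuz}
\Sigma_0=\iint_{(N_m(\A)\backslash G_m(\A))^2}\cW_1(x,y)\cW_2(x,y)\chi(x,y)\,dx\,dy.
\end{equation}
The integrand is unchanged if we replace $\varphi_2$ by $\varphi_2|\det|^s$ and $\chi(x,y)$ by $\chi(x,y)|\det xy|^s$.

Take the archimedean test functions to be convolutions of two functions which are finite on both sides under the maximal compact subgroup. The spectral expansion of the kernel \cite[\S4]{Art78} gives $\cW_1=\int\cW_\pi(\,\cdot\,;\varphi_1)\,d\pi$, and similarly for $\cW_2$. Residual representations are not generic, so $\pi$ runs over the isobaric sums of unitary cuspidal representations. For almost every $\pi$, the function $\cW_\pi$ is a nonzero constant times a product of local functions. The factor at $v$ is the element of the tensor square of the Whittaker model of $\pi_v$ which corresponds to the finite rank operator $\pi_v(\varphi_{1,v})$. Put
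$$
Z_{\pi,\pi'}(s)=\iint\cW_\pi(x,y;\varphi_1)\,\cW_{\pi'}(x,y;\varphi_2|\det|^s)\,\chi(x,y)|\det xy|^s\,dx\,dy.
$$
Then $\Sigma_0=\iint Z_{\pi,\pi'}(s)\,d\pi\,d\pi'$ for large real $s$.

The interchange of integrals is justified as follows. By Cauchy--Schwarz and Parseval, $\int|\cW_\pi(x,y)|d\pi$ is at most a function of $x$ times a function of $y$. Each of these is the $L^2$-norm, in one variable, of the Whittaker coefficient of a kernel in the other variable. Such kernels have uniform moderate growth as $L^2$-valued functions. By the usual integration by parts, the two functions are bounded by gauges: they have moderate growth in the simple roots, vanish unless the finite parts of the roots are bounded, and decrease rapidly in their archimedean parts. The same holds for $\pi'$. These bounds are integrable against $|\chi(x,y)||\det xy|^s$ for large $s$.

In the same way, $\Sigma_0^*=\iint Z^*_{\pi,\pi'}(-s)\,d\pi\,d\pi'$ for large $s$. Here $Z^*_{\pi,\pi'}(s)$ is defined for $\Re s\ll0$ by inverting $\chi(x,y)|\det xy|^s$ and replacing each Whittaker function $W(g)$ by $W(w_0g^{-t})$, with $w_0$ the antidiagonal permutation matrix.

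\emph{Step 2: separation.} Identity \eqref{eq:main} persists when we convolve $\varphi_1$ and $\varphi_2$ with spherical Hecke operators outside $S$. On $G_m$, compose each double coset operator with the translation by the archimedean scalar in $\R_{>0}$ which makes $|\det|=1$ on its support. Its eigenvalue on $\pi'|\det|^s$ is then independent of $s$. We may also convolve $\varphi_2$ with a central function $h\in C_c^\infty(\R_{>0})$.

Normalize $\pi'$ to be trivial on $\R_{>0}$, and note that $Z_{\pi,\pi'|\det|^{it}}(s)=Z_{\pi,\pi'}(s+it)$. The Hecke eigenvalues form a self-adjoint algebra of continuous functions on the compact space of unitary Satake parameters. They separate the pairs $(\pi,\pi')$ by \cite{JS81}. So \eqref{eq:main} and Stone--Weierstrass give, for almost all $(\pi,\pi')$ and all large integers $l$,
$$
\int_{\Re s=l}\hat h(s)Z_{\pi,\pi'}(s)\,ds=\int_{\Re s=-l}\hat h(s)Z^*_{\pi,\pi'}(s)\,ds,
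$$
where $\hat h$ is the Mellin transform. We let $h$ and the test functions at $S\smallsetminus S_0$ run through countable dense sets, so that one null set serves for all of them.

Hence $Z_{\pi,\pi'}$ and $Z^*_{\pi,\pi'}$ have the same inverse Mellin transform, which must decrease rapidly at both $0$ and $\infty$. They therefore continue to one entire function, bounded in vertical strips.

\emph{Step 3: the local factors.} We apply this, for almost all real parameters, to
$$
\pi=\eta\otimes\big(\pi_0|\cdot|^{it_0}\boxplus|\cdot|^{it_1}\boxplus\cdots\big),\qquad\pi'=\sigma|\cdot|^{it_0'}\boxplus|\cdot|^{it_1'}\boxplus\cdots,
$$
with enough characters added to reach degrees $n$ and $m$. The function $Z_{\pi,\pi'}(s)$ is an Euler product. Its factor at $v$ is a finite sum of products of two Rankin--Selberg integrals at $s+\frac12$, one for $\pi_v\times\pi_v'\chi_{1,v}$ and one for $\pi_v\times\pi_v'\chi_{2,v}$. We use their local theory from \cite{JPSS83,Jac09}.

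Outside $S$, the factor is $L(s+\frac12,\tau_v\times\pi_v\times\pi_v')$. At $v\in S\smallsetminus S_0$, it is this $L$-factor times an entire function in $\cB$. That function can be made nonzero at any given $s_0$. Indeed, $\varphi_{1,v}$ and $\varphi_{2,v}|\det|^{s_0}$ can be chosen to act by arbitrary operators on given finite sets of types for the maximal compact subgroups, and the normalized Rankin--Selberg integrals have no common zero.

At $v\in S_0$ all the $L$-factors are $1$, because $\eta_v$ is highly ramified. We claim that the local factor is a nonzero constant.

First, $\pi_v$ contains a $(\Gamma,\theta)$-eigenvector. The representation $\eta_v^{-1}\pi_v$ has conductor exponent at most $r$. A diagonal translate of its newvector gives a $\psi_v$-Whittaker function which is nonzero at $1$ and fixed by the lower triangular part of $\Gamma$. By the Iwahori decomposition, its projection to the character $1+Z\mapsto\psi_v(\sum Z_{i,i+1})$ of $\Gamma$ is still nonzero at $1$. The assertion follows, since $\xi-1$ is conjugate under $G_n(\Z)$ to the companion matrix of $T^n$, and $\eta_v(\det(1+Z))=\psi_v(\Tr Z)$. Likewise $\pi'_v$ contains a $(\Gamma',\theta^{-1})$-eigenvector.

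Let $W$ be the Whittaker function of a $(\Gamma,\theta)$-eigenvector. By Lemma \ref{lem:supp}, $W|_{G_m}$ is supported on $N_m\Gamma'$. A Whittaker function is determined by its restriction to $G_m$, so the eigenspace is a line and $W(1)\neq0$. The same argument on $G_m$ applies to the eigenvector $W'$ of $\pi_v'$. The local factors of $\cW_\pi$ and $\cW_{\pi'}$ are therefore nonzero multiples of $W\otimes W$ and $W'\otimes W'$. Each of the two Rankin--Selberg integrals equals $W(1)W'(1)$ times a volume. This proves the claim.

At every place, the product of the $\gamma$-factors of $\pi_v\times\pi_v'\chi_{i,v}$ for $i=1,2$ is that of $\tau_v\times\pi_v\times\pi_v'$. The signs in the two local functional equations multiply to a power of $\omega_v(-1)$ whose exponent is independent of $v$, so their product over all $v$ is $1$. By Step 2, the completed function $L(s,\tau\times\pi\times\pi')$ is entire, lies in $\cB$, and satisfies the functional equation.

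\emph{Step 4: conclusion.} This function is $L(s+it_0+it_0',\tau\times\pi_0\times\sigma\eta)$ times shifts of the completed $L$-functions of $\tau\times\pi_0\eta$, $\tau\times\sigma\eta$ and $\tau\eta$. The latter lie in $\cB$ and satisfy their functional equations. By varying the $t_j,t_j'$ with $j\geq1$, we can move their zeros and poles away from any given point. So $L(s,\tau\times\pi_0\times\sigma\eta)$ is entire, lies in $\cB$, and satisfies the functional equation. It is therefore nice.
\end{proof}

\section{The Sato--Tate conjecture}\label{sec:ST}

Let $k$ be totally real. A \emph{block representation} of $G_k=\Gal(\Qbar/k)$ is a two-dimensional constituent $\varrho$ of $V_\ell(C)\otimes\Qbar_\ell$, where $C/k$ is of $\GL_2$-type and its geometric factors have no CM. By work of Ribet (see \cite[\S3]{FG}), $\varrho$ is strongly irreducible and totally odd, and belongs to a pure compatible system with Hodge--Tate weights $0$ and $1$. Its determinant is the cyclotomic character times a character $\varepsilon$ of finite order.

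Two block representations are \emph{equivalent} if they are isomorphic on an open subgroup. In view of the determinants, it is the same to ask that they be twists of each other on an open subgroup. For a representation $V$ pure of weight $w$, put $a_\p(V)=\Tr V(\mathrm{Frob}_\p)/\Nm\p^{w/2}$.

\textbf{Potential modularity.} Call a totally real extension $F/k$ \emph{sufficient} for a finite set of block representations if they are modular over every totally real finite extension of $F$.

\begin{lemma}\label{lem:suff}
Sufficient fields exist. If $F'$ is sufficient and $F'/F$ is Galois and solvable, with $F\supseteq k$, then $F$ is sufficient.
\end{lemma}

\begin{proof}
The second assertion is solvable descent \cite[Lemma 2.2.2]{BLGGT14} for the extensions $EF'/E$. For the first, we may treat one representation at a time.

Choose a large prime $p$, split in the coefficient field, such that the compatible system has a reduction $\bar\varrho\colon G_k\to\GL_2(\mathbb F_p)$ with image containing $\SL_2(\mathbb F_p)$; see \cite[Lemma 7.1.3]{ACC23}. Fix an elliptic curve $C_0/\Q$ with surjective mod $3$ representation. Over the totally real field cut out by $\varepsilon$, consider the curve classifying elliptic curves $C_1$ with symplectic isomorphisms $C_1[p]\simeq\bar\varrho$ and $C_1[3]\simeq C_0[3]$. It is geometrically connected, and by oddness it has points at all real places. Moret-Bailly's theorem gives such a $C_1$ over a totally real field $F$, with good reduction above $p$.

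Let $E/F$ be totally real, with Galois closure $\tilde E$ over $\Q$. The group $G_{\tilde E}$ is normal in $G_\Q$ and contains the complex conjugations. Its images on $C_0[3]$ and $\bar\varrho$ therefore contain $\SL_2(\mathbb F_3)$ and $\SL_2(\mathbb F_p)$, and so do the images of $G_{E(\zeta_3)}$ and $G_{E(\zeta_p)}$ respectively. (This use of complex conjugations is Dieulefait's; compare \cite[Prop.~2.10]{DG26}.)

An elliptic curve over $E$ whose mod $3$ representation is absolutely irreducible over $E(\zeta_3)$ is modular \cite[Thm.~3]{FLS15}. So $C_1$ is modular over $E$. The $p$-adic representations of $C_1$ and of our system are congruent. Both are Barsotti--Tate, and hence potentially diagonalizable \cite[Lemma 4.4.1]{GK14}. The lifting theorem \cite[Thm.~4.2.1]{BLGGT14}, applied over a suitable quadratic CM extension, shows that $\varrho$ is modular over $E$.
\end{proof}

\textbf{Cuspidality.} Let $\varrho_1,\dots,\varrho_r$ be pairwise inequivalent block representations. We call $R=\bigotimes_i\Sym^{e_i}\varrho_i$ a \emph{block product}.

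\begin{proposition}\label{prop:cusp}
Let $F$ be sufficient for the $\varrho_i$, and suppose that the associated Hilbert newforms over $F$ have no supercuspidal components. Over any totally complex finite extension $L/F$, every block product agrees almost everywhere, after normalization, with a unitary cuspidal representation.
\end{proposition}

\begin{proof}
The newforms are tempered, so they satisfy Hypothesis \ref{hyp}. By Theorem \ref{thm:bc}, their base changes $\tau_i$ to $L$ satisfy the hypotheses of Theorem \ref{thm:tensor}. Here we regard the complex components as unitary principal series.

We identify representations with their Satake parameters at almost all places, and write tensor products as products. All the parameters below have absolute value $1$. By Theorem \ref{thm:tensor}, multiplication by $\tau_i$ preserves isobaric representations. Let $\langle\pi,\pi'\rangle$ be the order of the pole of the partial $L$-function of $\pi\times\pi'^\vee$ at $s=1$. The cuspidal representations are orthonormal for this pairing \cite{JS81,Sha81}, and $\langle\tau_i\pi,\pi'\rangle=\langle\pi,\tau_i^\vee\pi'\rangle$.

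First let $r=1$. Write $\tau=\tau_1$, with Satake parameters $\alpha,\beta$, and put $S_e=\Sym^e\tau$. For $e\leq2$ it is cuspidal, by the theorem of Gelbart and Jacquet. Suppose that $e\geq2$ and that $S_j$ is cuspidal for $j\leq e$. Then $\langle\tau S_e,\omega S_{e-1}\rangle=\langle S_e,\tau S_{e-1}\rangle=1$. So $S_{e+1}=\tau S_e-\omega S_{e-1}$ is isobaric. By adjunction, each of its cuspidal constituents $\sigma$ satisfies
$$
\tau\sigma=\omega S_e+\Pi_\sigma,
$$
with $\Pi_\sigma$ isobaric or zero. Counting degrees, there are at most two constituents.

Suppose that there are two. Then the sum of the $\Pi_\sigma$ has degree $2$ and parameters $\alpha^{e+2},\beta^{e+2}$. Let $\sigma'$ be a cuspidal constituent of some $\Pi_\sigma$. By adjunction, $\omega\sigma$ occurs in $\tau\sigma'$. By strong irreducibility and Chebotarev, there are infinitely many primes at which $\alpha/\beta$ is not a root of unity, since this ratio has bounded degree. At such a prime, only $\deg\sigma'$ of the parameters of $\tau\sigma'$ occur in $\omega S_{e+1}$. Thus $\deg\sigma\leq\deg\sigma'$. But $2\deg\sigma\geq e+1+\deg\sigma'$, so $e+1\leq\deg\sigma'\leq2$, a contradiction. Hence $S_{e+1}$ is cuspidal.

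For general $r$, write $R=R'\otimes\Sym^{e_r}\varrho_r$. Being a polynomial in the $\tau_i$ and their central characters, $R$ is an integral combination of cuspidal representations. By induction on $r$, the irreducible constituents of $R'\otimes R'^\vee$ and of $\Sym^{e_r}\varrho_r\otimes\Sym^{e_r}\varrho_r^\vee$ are cuspidal. By inequivalence, the only constituent that these Galois representations share is the trivial one, which occurs once in each. By Chebotarev, $\langle R,R\rangle=1$. Since $R$ has positive degree, it is cuspidal.
\end{proof}

\textbf{Descent of equidistribution.} Let $k/k_0$ be a Galois extension of totally real fields, and let $K/k_0$ be finite with $[Kk:K]\leq2$. Let $R$ be a nontrivial block product. If $Kk=K$, put $R^\sharp=R|_{G_K}$. Otherwise let $\iota\in G_K\smallsetminus G_{Kk}$, assume that the $2r$ representations $\varrho_i,\varrho_i^\iota$ are pairwise inequivalent, and let $R^\sharp$ be the tensor induction of $R$ from $G_{Kk}$ to $G_K$.

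\begin{proposition}\label{prop:cancel}
For every finite extension $L/K$ and every unitary Hecke character $\nu$ of $L$, we have
\begin{equation}\label{eq:cancel}
\sum_{\Nm\p\leq x}\nu(\p)\,a_\p(R^\sharp|_{G_L})=o(x/\log x).
\end{equation}
\end{proposition}

\begin{proof}
Sufficiency refers to the $\varrho_i$ and all their conjugates over $k_0$.

\emph{Step 1.} Suppose that $L$ is totally complex and that $Lk$ contains a field $F$ as in Proposition \ref{prop:cusp}. By Wiener--Ikehara, it suffices that the partial $L$-function of $R^\sharp\otimes\nu$ be holomorphic and nonzero on $\Re s\geq1$. Over $Lk$, the representation $R^\sharp$ is a nontrivial block product, and hence cuspidal of degree greater than $1$. This settles the case $Lk=L$.

Otherwise, extend $\nu$ to a Hecke character $\tilde\nu$ of $Lk$. Our $L$-function is the Asai $L$-function of the cuspidal representation $R\otimes\tilde\nu$. Both it and its twist by the quadratic character of $Lk/L$ are meromorphic and have no zero on $\Re s=1$, by \cite[Thm.~5.1]{Sha81}. Their product is the $L$-function of $R^\sharp\otimes\nu$ over $Lk$, which has no pole there. So neither has a pole.

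\emph{Step 2.} Suppose only that $Lk$ contains a sufficient field $F$. The supercuspidal components disappear after suitable finite extensions of finitely many completions of $k_0$. By weak approximation, there are totally real extensions $F_j/k_0$ of a fixed degree all of whose completions above these places contain the required extensions. Let $N_j$ be the Galois closure over $k_0$ of a totally imaginary quadratic extension of $F_j$. We may require $N_j$ to split at any further finite set of primes. By Chebotarev, we can thus make the Galois extensions $L_j=LN_j$ of $L$ pairwise linearly disjoint. Their degrees over $L$ are at most some fixed $d$, and Step 1 applies to them with the field $FF_j$.

Let $w_j(\p)$ be $[L_j:L]$ if $\p$ splits completely in $L_j$, and $0$ otherwise. By Step 1, \eqref{eq:cancel} holds with the weight $w_j(\p)$ inserted. By Chebotarev, the functions $w_j-1$ are pairwise orthogonal for natural density and have mean square at most $d$. Apply Cauchy--Schwarz to $1-\frac1J\sum_{j\leq J}w_j$. It bounds the left side of \eqref{eq:cancel} by
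$$
\big(\dim R^\sharp\cdot\sqrt{d/J}+o(1)\big)\,x/\log x.
$$
Now let $J\to\infty$.

\emph{Step 3.} In general, choose a sufficient field $F$ which is Galois over $k_0$. By Brauer's theorem, the trivial character of $\Gal(FL/L)$ is an integral combination of characters induced from one-dimensional characters of solvable subgroups $\Gal(FL/L_i)$. Each extension $F/(F\cap L_i)$ is solvable, so $(F\cap L_i)k$ is sufficient by Lemma \ref{lem:suff}. Step 2 applies to each $L_i$. Since primes of degree greater than $1$ are negligible, \eqref{eq:cancel} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Choose varieties $C_j/k$ of $\GL_2$-type which account for the non-CM factors of $A_{\Qbar}$. Let $\mathbf G$ be the $\ell$-adic monodromy group of $A\times\prod_jC_j$ over $K$, and let $\mathbf D$ be the derived group of its identity component. On an open subgroup, the Tate module is a sum of block representations and characters. By Goursat's lemma, $\mathbf D=\SL_2^r$, with one factor for each equivalence class of block representations. Choose representatives $\varrho_1,\dots,\varrho_r$ in the Tate modules of the $C_j$.

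The monodromy group of $A$ contains the scalars, by Bogomolov's theorem. So a nontrivial irreducible character of the Sato--Tate group takes the value $a_\p(V)$ on the class of $\p$, for some pure irreducible representation $V$ of $\mathbf G$ which is not a power of the cyclotomic character. By Weyl's criterion, we must show that $a_\p(V)$ has mean zero.

The identity component of $\mathbf G/\mathbf D$ is a torus. By Clifford theory and Brauer's theorem, every pure representation $U$ of this group is an integral combination of representations induced from characters of open subgroups of $G_K$. These characters are Hodge--Tate, so they are algebraic Hecke characters, and they have the weight of $U$.

If $\mathbf D$ acts trivially on $V$, take $U=V$. Hecke's theorem shows that the mean of $a_\p(V)$ is the multiplicity in $V$ of a power of the cyclotomic character, which is zero.

Otherwise, $V|_{\mathbf D}$ contains a nontrivial block product $R$. Since $R$ is a representation of all of $\mathbf G$, we have $V\simeq R\otimes U$ with $U=\operatorname{Hom}_{\mathbf D}(R,V)$. Decompose $U$ as above, and apply Proposition \ref{prop:cancel} with $k_0=k$.
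\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By a result of Wu \cite[Prop.~3.2]{FG} and Faltings's theorem, the simple factor of $A_{0,\Qbar}$ is a factor of a variety $C/k$ of $\GL_2$-type. If $k=k_0$, we conclude by Theorem \ref{thm:1}.

In general, let $K/k_0$ be finite, and define $\mathbf G$, $\mathbf D$ and $V$ as above from $A_0\times\operatorname{Res}_{k/k_0}C$ over $K$. By \cite[Props.~2.6--2.8]{FG}, the factors of $\mathbf D$ are indexed by the embeddings of $M$. The group $G_K$ permutes them through its action on $M$. In particular, $\Gal(Kk/K)$ permutes them freely.

The case in which $\mathbf D$ acts trivially on $V$ is as before. It remains to show that $a_\p(V)$ has mean zero for every pure $V$ with $V^{\mathbf D}=0$. This condition is stable under restriction to open subgroups. By Artin's induction theorem we may therefore assume that $\Gal(Kk/K)$ is cyclic, and so of order at most $2$.

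The case $Kk=K$ has been treated. Otherwise, decompose $V$ into $\mathbf D$-isotypic components. A pair of components exchanged by $G_K$ is induced from $G_{Kk}$, and so has mean zero. For a stable component, the exponents $e_i$ are constant on the orbits of factors, which all have size $2$. Choosing one factor in each orbit gives a nontrivial block product $R$. The component is then $R^\sharp\otimes U$, with $U$ a representation of $\mathbf G/\mathbf D$. Proposition \ref{prop:cancel} completes the proof.
\end{proof}

\subsection*{Examples: modular Jacobians and elliptic curves}
Each $A_f$ is of $\GL_2$-type over $\Q$, and $J_0(N)$ and $J_1(N)$ are isogenous to products of such varieties. An elliptic curve with totally real invariant $j$ is geometrically isomorphic to one defined over $\Q(j)$. Corollary \ref{cor} thus follows from Theorem \ref{thm:1}. Part i) removes the condition in \cite[Cor.~1.3]{FG} that the field generated by the $a_m^2/\varepsilon(m)$ have degree at most $2$.

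\end{document}
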